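# Cubically many equilibria in Maxwell's problem on point charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maxwell asserted that the field of $n$ point charges in $\mathbb R^3$ has at most $(n-1)^2$ equilibria. This was recently disproved for $n=5$, but the known constructions give only $O(n)$ equilibria. We construct $n$ charges with $n^3/27-O(n^2)$ nondegenerate equilibria, so no quadratic bound holds. With positive charges we obtain $(3/2-o(1))n^2$ equilibria, and with equal charges $cn^{3/2}$. In $\mathbb R^d$, $d\ge3$, we obtain $cn^d$ equilibria for every Riesz or logarithmic potential. This is the exact order of growth for the Newtonian potential in every even dimension $d\ge4$, and for the logarithmic potential in every dimension $d\geq 3$.

## 1. Introduction

Put $K_p(x)=|x|^{-p}$ for $p>0$ and $K_0(x)=-\log|x|$. Nonzero real charges $q_1,\dots,q_n$ at distinct points $a_1,\dots,a_n\in\mathbb R^d$ have the potential
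$$V(x)=\sum_{i=1}^n q_iK_p(x-a_i).$$
Its critical points are called *equilibria*. Let $M_{d,p}(n)$ be the supremum of their number over the configurations whose equilibria are all nondegenerate.

*Maxwell's problem* is to estimate $M(n)=M_{3,1}(n)$. We write $M^+(n)$ for the same supremum over positive charges, and $M^=(n)$ for the supremum over charges all equal to $1$. Maxwell's conjecture ([Max, §113], as formulated in [GNS]) states that $M(n)\le(n-1)^2$.

Bauer, Catanese and Di Scala [BCD] studied the case $p=0$ with unit charges, whose level sets are higher dimensional lemniscates. They asked how many critical points can occur, and related this question to Maxwell's problem.

### Previous results

Gabrielov, Novikov and Shapiro [GNS] proved the first upper bound for $M(n)$. It was improved by Zolotov [Z], and then to $2^n(3n-2)^3$ by Edelsbrunner, Fillmore and Oliveira [EFO]. Enciso and Peralta-Salas [EP] proved that positive charges always have finitely many equilibria, at most $2^{n-4}(n-1)(9n^2+9n+10)$. When $p$ is an even integer the field is rational, and polynomial upper bounds are known [Z, EFO].

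The best lower bounds were linear. In [EFO] there are configurations of equal charges with $(25/7-\varepsilon)n$ equilibria. Arathoon, Ball and Kvalheim [ABK] disproved Maxwell's conjecture by showing that $M^+(5)\ge24$, and they proved $M^+(n)\ge10n-O(1)$. Binyamini, Kiro, Logunov, Novikov and Zakharov [BKLNZ, §1] note that they know of no superlinear examples. In particular, Maxwell's bound could still have been true for all large $n$.

### New results

**Theorem 1.** *For the Coulomb potential in $\mathbb R^3$ the following hold.*

*(a) If $n\equiv1\pmod 6$, then*
$$M(n)\ \ge\ \frac{n+2}{27}\,(n-1)^2 .$$
*For all $n$, we have $M(n)\ge n^3/27-O(n^2)$.*

*(b) $M^+(n)\ge\left(\tfrac32-o(1)\right)n^2$.*

*(c) $M^=(n)\ge c\,n^{3/2}$ for some $c>0$ and all large $n$.*

Thus Maxwell's conjecture has the wrong exponent. It also fails for every sufficiently large $n$ when the charges are positive, that is, for gravitating point masses.

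**Theorem 2.** *Let $d\ge3$ and $p\ge0$. There is $c=c(d,p)>0$ such that, for all large $n$, some configuration of $n$ charges $\pm1$ in $\mathbb R^d$ has at least $cn^d$ equilibria, all nondegenerate. If $p$ is an even integer, then for large $n$*
$$c\,n^d\le M_{d,p}(n)\le\big((p+2)(n-1)+1\big)^d .$$

The upper bound is the standard Bézout estimate; the matching lower bound is new. Taking $p=d-2$, we find that **the answer to Maxwell's problem is $\Theta(n^d)$ in every even dimension $d\ge4$**.

Taking $p=0$, we find that the answer for logarithmic potentials is $\Theta(n^d)$ in every dimension $d\ge3$, whereas it is $n-1$ in the plane. This uses charges of both signs, so it does not contradict the linear bound conjectured in [BCD].

We do not prove a polynomial upper bound for $M(n)$. Theorem 2 suggests that $n^3$ is its true order.

### Method

We first place charges in an external field given by a harmonic polynomial of degree $L$, in such a way that each charge creates $L(L-1)$ equilibria. We then produce the external field by distant charges. Harmonic polynomials of degree at most $L$ form a space of dimension $(L+1)^2$, but the one we need costs only $2L-1$ signed charges, or $(1/6+o(1))L^2$ positive charges.

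The idea of inserting axial pairs of charges at successive scales comes from [ABK], whose construction corresponds to $L=3$. Adding up critical points from separated scales is in the spirit of Viro's patchworking.

## 2. Preliminaries

Let $\nu(F)$ be the number of nondegenerate critical points of $F$. It is unchanged by a *rescaling* $F(x)\mapsto AF(\lambda x)+C$ with $A,\lambda>0$. We use two standard facts throughout.

* **Persistence.** Nondegenerate critical points persist under $C^2$-small perturbations. For harmonic functions, locally uniform convergence implies local $C^2$ convergence.
* **Separation of scales.** Suppose that finitely many rescalings of a family of functions converge, and that the ratios of their scales $\lambda$ tend to $0$ or $\infty$. Take finitely many *nonzero* nondegenerate critical points of each limit, near which the convergence is $C^2$. These eventually give pairwise distinct nondegenerate critical points of the original function.

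**Lemma 3.** *Suppose a potential of at most $n$ charges has at least $N$ nondegenerate critical points. By adding charges $+1$ and moving the charges slightly, one obtains $n$ charges at distinct points with at least $N$ equilibria and no degenerate equilibrium.*

*Proof.* Add the missing charges far away and separate any coincident charges. The $N$ critical points persist.

The Hessian of $K_p$ is invertible at every $x\neq0$: writing $K_p=k(r)$, its eigenvalues are $k''(r)$ and $k'(r)/r$. Hence $(x,a_1)\mapsto\nabla V(x)$ is a submersion. By parametric transversality, $V$ has only nondegenerate critical points for almost every $a_1$. (This argument is due to Morse and Cairns [MC].) ∎

It therefore suffices to bound $\nu(V)$ from below for potentials of at most $n$ charges. All our critical points come from the next lemma.

**Lemma 4.** *Let $a\ne b$ be positive, and let*
$$F(r,t_1,\dots,t_k)=r^af_1(t_1)+r^b\sum_{i=2}^kf_i(t_i),\qquad r>0 .$$
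*Suppose that each $\tau_i$ is a nondegenerate critical point of $f_i$, and that $f_1(\tau_1)\cdot\sum_{i\ge2}f_i(\tau_i)<0$. Then $F$ has a nondegenerate critical point with $t=\tau$.*

*Proof.* At $t=\tau$ all the first $t$-derivatives vanish, and $F=\alpha r^a+\beta r^b$ with $\alpha\beta<0$. This function of $r>0$ has exactly one critical point, which is nondegenerate. The Hessian of $F$ there is diagonal with nonzero diagonal entries. ∎

## 3. Axial charges in a polynomial field

In Sections 3–5 we take $d=3$ and $p=1$. Let $P_l$ be the Legendre polynomial. For a unit vector $u$ put
$$Z_l^u(x)=|x|^lP_l(u\cdot x/|x|).$$
This is a homogeneous harmonic polynomial of degree $l$, and $|Z_l^u(x)|\le|x|^l$. For real $s\neq0$,
$$\frac1{|sx-u|}=\sum_{l\ge0}s^lZ_l^u(x),\qquad |sx|<1. \tag{1}$$
The left side is the potential of the positive charge $1/|s|$ at the point $u/s$.

Let $e=(0,0,1)$ and $Z_l=Z_l^e$. A *zonal polynomial* is a linear combination of the $Z_l$. In cylindrical coordinates $(\rho,\phi,x_3)$, put
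$$S_L=\operatorname{Re}(x_1+ix_2)^L=\rho^L\cos L\phi .$$

**Proposition 5.** *Let $L\ge3$ be odd and let $J\ge1$. There are a potential $U$ of $2J$ positive charges and a zonal polynomial $G$ of degree at most $L-1$ such that*
$$\nu(U+S_L+G)\ge2JL(L-1).$$

*Proof.* **Step 1: two homogeneous terms.** Let $k=L\pm1$. In the coordinates $(\rho,\phi,v)$ off the axis, where $v=x_3/\rho$,
$$S_L\pm Z_k=\rho^L\cos L\phi\pm\rho^kg_k(v),\qquad g_k(v)=Z_k(1,0,v).$$
The polynomial $g_k(v)=(1+v^2)^{k/2}P_k\big(v/\sqrt{1+v^2}\big)$ has degree $k$ and $k$ simple real zeros. So it has $k-1$ critical points, all nondegenerate and with nonzero critical values.

For each of them, there are $L$ critical points of $\cos L\phi$ at which $\cos L\phi$ has the sign opposite to $\pm g_k$. By Lemma 4, $S_L\pm Z_k$ has at least $L(k-1)$ nondegenerate critical points off the axis.

**Step 2: one pair of charges.** Put
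$$T(x)=\frac1{2|x-e|}+\frac1{2|x+e|}-(Z_0+Z_2+\dots+Z_{L-1}).$$
By (1), $T=Z_{L+1}+Z_{L+3}+\cdots$ for $|x|<1$. Hence, locally uniformly on $\mathbb R^3\setminus\{0\}$,
$$\lim_{\mu\to0}\mu^{-L-1}T(\mu x)=Z_{L+1},\qquad \lim_{\mu\to\infty}\mu^{-L+1}T(\mu x)=-Z_{L-1}. \tag{2}$$

Let $\Phi=S_L+QT$. As $Q\to+\infty$, (2) gives
$$Q^L\Phi(x/Q)\to S_L+Z_{L+1},\qquad Q^{-L}\Phi(Qx)\to S_L-Z_{L-1}.$$
By Step 1 and separation of scales, we can fix $Q>0$ such that $\Phi$ has at least
$$L^2+L(L-2)=2L(L-1)$$
nonzero nondegenerate critical points.

**Step 3: many pairs.** Put
$$W(x)=S_L(x)+Q\sum_{j=1}^J\lambda^{jL}\,T(x/\lambda^j).$$
This has the required form $U+S_L+G$, with positive charges at the points $\pm\lambda^je$.

By (2), $\mu^{-L}T(\mu x)\to0$ both as $\mu\to0$ and as $\mu\to\infty$. Therefore, for each $i=1,\dots,J$,
$$\lambda^{-iL}W(\lambda^ix)\to\Phi(x)\qquad(\lambda\to\infty),$$
locally uniformly away from $0$ and $\pm e$. Separation of scales gives $\nu(W)\ge 2JL(L-1)$ for large $\lambda$. ∎

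## 4. Producing the field: proof of Theorem 1(a)

Define the *cost* $\kappa(H)$ of a harmonic polynomial $H$ as the least $k$ with the following property. For every closed ball $B$ and every $\varepsilon>0$, there are a constant $C$ and a potential $V$ of at most $k$ charges outside $B$ such that
$$|V+C-H|<\varepsilon\quad\text{on }B.$$
Define $\kappa^+(H)$ in the same way, using only positive charges.

Constants have cost zero. The conditions $\kappa\le k$ and $\kappa^+\le k$ are preserved under locally uniform limits. In the situation of Proposition 5, persistence and Lemma 3 give
$$\begin{aligned}M(n)&\ge2JL(L-1)&&\text{if } n\ge2J+\kappa(S_L+G),\\ M^+(n)&\ge2JL(L-1)&&\text{if } n\ge2J+\kappa^+(S_L+G).\end{aligned}\tag{3}$$

Below, $O(s)$ denotes an error that is uniformly $O(s)$ on each fixed ball as $s\to0^+$.

**Lemma 6.** *Let $H=\sum_{i=1}^kw_iZ_l^{u_i}+H'$, where $H'$ is harmonic of degree less than $l$. For $s>0$ put*
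$$H_s=H'-\sum_{j<l}s^{j-l}\sum_{i=1}^kw_iZ_j^{u_i}.$$
*Then $\kappa(H)\le k+\sup_s\kappa(H_s)$. If all $w_i\ge0$, the same inequality holds for $\kappa^+$.*

*Proof.* By (1),
$$H=s^{-l}\sum_i\frac{w_i}{|sx-u_i|}+H_s+O(s).$$
Given $B$ and $\varepsilon$, first fix $s$ so small that the error is below $\varepsilon/2$ on $B$ and the points $u_i/s$ lie outside $B$. Then approximate the fixed polynomial $H_s$ within $\varepsilon/2$. ∎

Taking $k=1$ and $u_1=e$, we get by induction
$$\kappa(G)\le l\quad\text{for every zonal polynomial $G$ of degree at most } l. \tag{4}$$

We next use regular polygons. Fix $m\ge3$. For $t\in(-1,1)$ and $\sigma=\pm1$, let $\Pi(t,\sigma)$ be the set of the $m$ unit vectors with third coordinate $t$ and with $e^{im\phi}=\sigma$. Put
$$R_l(t,\sigma)=\frac1m\sum_{u\in\Pi(t,\sigma)}Z_l^u .$$
Let $P_l^m(t)=(1-t^2)^{m/2}P_l^{(m)}(t)$, and set
$$Y_l=2\frac{(l-m)!}{(l+m)!}\,|x|^lP_l^m(x_3/|x|)\cos m\phi\quad(l\ge m),\qquad Y_l=0\quad(l<m).$$
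Averaging over $\Pi(t,\sigma)$ removes every angular frequency not divisible by $m$. So the addition theorem for Legendre polynomials gives
$$R_l(t,\sigma)=P_l(t)Z_l+\sigma P_l^m(t)Y_l\qquad(l<2m). \tag{5}$$

Now take $m=L$ odd. Since $P_L(0)=0$, the polynomial $R_L(0,1)$ is a positive multiple of $S_L$. For $j<L$, the polynomial $R_j(0,1)$ is zonal. Define
$$\zeta(l)=\sup\{\kappa^+(G):G\text{ zonal},\ \deg G\le l\}.$$
For every zonal $G$ of degree at most $L-1$, Lemma 6 and (4) give
$$\kappa(S_L+G)\le2L-1,\qquad\kappa^+(S_L+G)\le L+\zeta(L-1). \tag{6}$$

*Proof of Theorem 1(a).* Let $n=6J+1$ with $J\ge1$, and let $L=2J+1$. Then $n=2J+(2L-1)$, so (3) and (6) give
$$M(n)\ge(2J)^2(2J+1)=\frac{(n-1)^2(n+2)}{27}.$$
The estimate for all $n$ follows because $M$ is nondecreasing, by Lemma 3. ∎

For example, $31$ charges can have $1100$ equilibria, while Maxwell's bound is $900$.

## 5. Positive charges: proof of Theorem 1(b)

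We will show that $\zeta(L)\le(1/6+o(1))L^2$.

### Removing one degree

Suppose a continuous family of vectors spans $\mathbb R^k$ and has mean zero with respect to a measure of full support. Then every vector of $\mathbb R^k$ is a nonnegative combination of at most $k$ members of the family.

Indeed, a linear functional that is nonnegative on the family has mean zero. It therefore vanishes on the family, and so is zero. Hence the convex cone generated by the family is all of $\mathbb R^k$, and Carathéodory's theorem for cones applies.

For $l\ge1$, the $Z_l^u$ span the $(2l+1)$-dimensional space of homogeneous harmonic polynomials of degree $l$, and their mean over $u$ is zero. Lemma 6 and induction give the preliminary bound
$$\zeta(L)\le\sum_{l=1}^L(2l+1)=L^2+2L. \tag{7}$$

To improve it, fix an odd $m\ge3$. For $l<2m$ put
$$E_l=\operatorname{span}\{Z_j,Y_j:j\le l\},\qquad\gamma_m(l)=\sup_{H\in E_l}\kappa^+(H).$$
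Then $\gamma_m(m-1)=\zeta(m-1)$ and $\zeta(2m-1)\le\gamma_m(2m-1)$.

For $m\le l<2m$, the vectors $R_l(t,\sigma)$ span the plane $\operatorname{span}\{Z_l,Y_l\}$ and have mean zero over $(t,\sigma)$. So each vector of this plane is a nonnegative combination of two of them. By (5), the polynomial $H_s$ of Lemma 6 then lies in $E_{l-1}$. Thus
$$\gamma_m(l)\le\gamma_m(l-1)+2m\qquad(m\le l<2m). \tag{8}$$

### Removing two degrees with one polygon

Call an even integer $l\in(m,2m)$ *good* if there is $t_0\in(-1,1)$ with
$$P_l^m(t_0)=0\quad\text{and}\quad P_l(t_0)<0,$$
and *bad* otherwise.

**Lemma 7.** *If $l$ is good, then $\gamma_m(l+1)\le\gamma_m(l-1)+m+1$.*

*Proof.* Write $\equiv$ for equality modulo $E_{l-1}$, and let
$$H\equiv aZ_{l+1}+bY_{l+1}+a'Z_l+b'Y_l .$$
Up to constant factors, $P_l^{(m)}$ and $P_{l+1}^{(m)}$ are consecutive Gegenbauer polynomials. So $t_0$ is a simple zero of $P_l^m$, and $P_{l+1}^m(t_0)\ne0$.

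Put $w_0=|b/P_{l+1}^m(t_0)|$. Cost bounds pass to limits, so we may assume that $b\neq0$ and $a\ne w_0P_{l+1}(t_0)$. Let $\sigma$ be the sign of $b/P_{l+1}^m(t_0)$.

For small $s>0$, the inverse function theorem gives $t=t(s)\to t_0$ with
$$\frac{P_l^m(t)}{P_{l+1}^m(t)}=\frac{sb'}b .$$
Put $w=\sigma b/P_{l+1}^m(t)$, so that $w\to w_0>0$. Consider the following potential of $m$ positive charges:
$$A_s=\frac{w}{m\,s^{l+1}}\sum_{u\in\Pi(t,\sigma)}\frac1{|sx-u|}\ \equiv\ wR_{l+1}(t,\sigma)+\frac ws R_l(t,\sigma)+O(s).$$
By (5), its coefficients of $Y_{l+1}$ and $Y_l$ are exactly $b$ and $b'$. Hence
$$H-A_s\equiv\alpha Z_{l+1}+\frac\beta sZ_l+O(s),\qquad\alpha=a-wP_{l+1}(t),\quad\beta=sa'-wP_l(t).$$
As $s\to0$, the number $\alpha$ has a nonzero limit, and $\beta\to-w_0P_l(t_0)>0$.

Put $\tau=s\alpha/\beta$. Since $l$ is even,
$$B_s=\frac{\beta}{s\,\tau^l}\cdot\frac1{|\tau x-e|}$$
is the potential of one *positive* charge. By (1),
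$$B_s\equiv\frac\beta sZ_l+\alpha Z_{l+1}+O(s).$$

Thus $H=A_s+B_s+H_s+O(s)$ with $H_s\in E_{l-1}$, and all $m+1$ charges tend to infinity as $s\to0$. As in Lemma 6, we first fix $s$ and then approximate $H_s$. ∎

**Lemma 8.** *As $m\to\infty$ through odd integers, the number of bad $l$ is $o(m)$.*

*Proof.* Since $l-m$ is odd, $P_l^m$ is an odd function. If $l\equiv2\pmod4$, then $P_l(0)<0$, so $l$ is good with $t_0=0$. It remains to consider $4\mid l$, in which case $P_l(0)>0$.

Take a sequence of such pairs $(m,l)$ with $m\to\infty$ and $m/l\to\mu<1$. Put $\omega=\sqrt{1-\mu^2}$. By the associated Legendre equation, $f(y)=P_l^m(\sin(y/l))$ satisfies
$$f''-\frac{\tan(y/l)}{l}f'+\Big(1+\frac1l-\frac{m^2}{l^2\cos^2(y/l)}\Big)f=0,\qquad f(0)=0,\quad f'(0)\ne0.$$
The even function $P_l(\sin(y/l))$ satisfies the same differential equation with $m$ replaced by $0$. Continuous dependence on the coefficients gives, locally uniformly in $y$,
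$$\frac{f(y)}{f'(0)}\to\frac{\sin\omega y}{\omega},\qquad\frac{P_l(\sin(y/l))}{P_l(0)}\to\cos y .$$

Suppose that $1/\omega$ is not an even integer. Then $e^{i\pi/\omega}\ne1$, so $\cos(j\pi/\omega)<0$ for some integer $j$. For large $m$, the function $f$ has a zero near $j\pi/\omega$, and $P_l(\sin(y/l))<0$ at that zero. So $l$ is eventually good.

It follows that every limit point of $l/m$ along bad pairs with $m\to\infty$ lies in the countable compact set
$$X=\{1\}\cup\big\{(1-1/(4k^2))^{-1/2}:k=1,2,\dots\big\}.$$
Cover $X$ by finitely many open intervals of total length less than $\varepsilon$. For large $m$, every bad $l$ has $l/m$ in one of these intervals. Hence there are at most $\varepsilon m+O_\varepsilon(1)$ bad values of $l$. ∎

*Proof of Theorem 1(b).* Split the degrees $m+1,\dots,2m-1$ into $(m-1)/2$ pairs $\{l,l+1\}$ with $l$ even. Apply Lemma 7 to the good pairs. Apply (8) to the bad pairs and to the degree $m$. By Lemma 8,
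$$\zeta(2m-1)\le\zeta(m-1)+\frac{m^2}2+o(m^2).$$

Let $A=\limsup\zeta(L)/L^2$, which is finite by (7). Given $L$, take the least odd $m\ge3$ with $2m-1\ge L$, so that $m=L/2+O(1)$. Since $\zeta$ is nondecreasing, we get $A\le A/4+1/8$. Thus $A\le1/6$.

Given $n$, choose an odd $L=\sqrt{3n}+O(1)$. Then $L+\zeta(L-1)\le n/2+o(n)$. By (3) and (6) we may take $2J\ge n/2-o(n)$, and so
$$M^+(n)\ge2JL(L-1)\ge\big(\tfrac32-o(1)\big)n^2 .\qquad∎$$

## 6. All dimensions and exponents: proof of Theorem 2

Fix $d\ge3$ and $p\ge0$. For $p>0$, let $C_l$ be the Gegenbauer polynomial $C_l^{(p/2)}$. For $p=0$ and $l\ge1$, define $C_l(\cos\theta)=\cos(l\theta)/l$. Put
$$Z_l^u(x)=|x|^lC_l(u\cdot x/|x|).$$
This is a homogeneous polynomial of degree $l$, and it agrees with the earlier notation when $(d,p)=(3,1)$. The generating function of the $C_l$ gives
$$K_p(x-au)=K_p(au)+\sum_{l\ge1}a^{-p-l}Z_l^u(x),\qquad|x|<a. \tag{9}$$
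Let $e_1,\dots,e_d$ be the standard basis.

**Proposition 9.** *There is $c_1>0$ such that, for all large $L$, some linear combination $H$ of the polynomials $Z_l^{e_i}$ with $1\le l\le L$ and $1\le i\le d-1$ satisfies $\nu(H)\ge c_1L^d$.*

*Proof.* The zeros of $C_l$ are real and simple. They have the form $\cos\big((j\pi+O(1))/l\big)$ for $j=1,\dots,l$, uniformly in $j$ [Sz, Theorem 8.9.1]. Between consecutive zeros lies exactly one critical point. It is nondegenerate, and the critical values alternate in sign.

So there is $c_0>0$ such that, for all large $l$, the interval $I=(-d^{-1/2},d^{-1/2})$ contains at least $c_0l$ critical points of $C_l$ with positive value, and at least $c_0l$ with negative value.

Put
$$H_l=Z_l^{e_1}\quad(l\text{ even}),\qquad H_l=\sum_{i=2}^{d-1}Z_l^{e_i}\quad(l\text{ odd}).$$
On the half-space $x_d>0$, use the coordinates $r=|x|$ and $t_i=x_i/|x|$ for $i\le d-1$. Their range contains $(0,\infty)\times I^{d-1}$. Writing $\{l,l+1\}=\{a,b\}$ with $a$ even, we have
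$$H_l+H_{l+1}=r^aC_a(t_1)+r^b\sum_{i=2}^{d-1}C_b(t_i).$$

In Lemma 4, choose critical points in $I$ with $C_a(\tau_1)<0$ and with $C_b(\tau_i)>0$ for $i\ge2$. For large $l$, this gives at least $(c_0l)^{d-1}$ nonzero nondegenerate critical points of $H_l+H_{l+1}$.

Now let
$$H=\sum_{j=1}^L\varepsilon^{j(j-1)/2}H_j .$$
In $H(\varepsilon^{-l}x)$, the coefficient of $H_j$ is $\varepsilon^{j(j-1)/2-lj}$. The exponent is minimal exactly at $j=l$ and $j=l+1$. Therefore
$$\varepsilon^{l(l+1)/2}H(\varepsilon^{-l}x)\to H_l+H_{l+1}\qquad(\varepsilon\to0,\ 1\le l<L).$$
For small $\varepsilon$, separation of scales gives
$$\nu(H)\ge\sum_{l_0\le l<L}(c_0l)^{d-1},$$
where $l_0$ depends only on $d$ and $p$. ∎

*Proof of Theorem 2.* Consider the dipole potential
$$D_{a,u}(x)=-a\,\partial_aK_p(x-au)=\text{const}+\sum_{l\ge1}(p+l)a^{-p-l}Z_l^u(x),$$
where the expansion comes from (9). On any fixed ball, as $a\to\infty$,
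$$\frac{a^{p+l}}{p+l}D_{a,u}=Z_l^u+\big(\text{a linear combination of }1,Z_1^u,\dots,Z_{l-1}^u\big)+O_{C^2}(1/a).$$
Induct on the degree as in Lemma 6. Every linear combination of $1,Z_1^u,\dots,Z_L^u$ can then be approximated arbitrarily well in $C^2$ on the ball by a constant plus a linear combination of $L$ dipoles located outside it.

Apply this to the polynomial $H$ of Proposition 9, on a ball containing the critical points found there. We obtain a sum
$$F=\sum_jb_jD_{a_j,u_j}$$
of at most $(d-1)L$ dipoles with $\nu(F)\ge c_1L^d$. Now
$$V_\eta=\sum_j\Big[K_p\big(x-(1-\eta b_j)a_ju_j\big)-K_p(x-a_ju_j)\Big]$$
is a potential of at most $2(d-1)L$ charges $\pm1$. As $\eta\to0$, we have $V_\eta/\eta\to F$ in $C^2$ on the ball. Taking $L=\lfloor n/(2d-2)\rfloor$ and applying Lemma 3 proves the lower bound.

If $p$ is an even integer, every nondegenerate equilibrium is a nonsingular solution of
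$$\sum_iq_i(x-a_i)\prod_{j\ne i}|x-a_j|^{p+2}=0 .$$
These are $d$ polynomial equations of degree at most $(p+2)(n-1)+1$. Bézout's theorem gives the upper bound. ∎

## 7. Equal charges: proof of Theorem 1(c)

Return to $(d,p)=(3,1)$. For large $L$, Proposition 9 gives a harmonic polynomial $H$ of degree at most $L$ with $H(0)=0$ and $\nu(H)\ge c_1L^3$.

By the theorem of Bondarenko, Radchenko and Viazovska [BRV], there is a spherical $2L$-design $u_1,\dots,u_k\in\mathbb S^2$ with $k\le CL^2$, where $C$ is an absolute constant. This means that the average over the $u_i$ of any polynomial of degree at most $2L$ equals its average over the sphere.

For $s=(s_1,\dots,s_k)$ near $\mathbf 1=(1,\dots,1)$, let $V_s$ be the potential of unit charges at the points $u_i/s_i$. By (1), the terms of degrees $1,\dots,L$ in its Taylor series at the origin add up to
$$\Psi(s)=\sum_{l=1}^L\sum_{i=1}^ks_i^{\,l+1}Z_l^{u_i}.$$
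The design property gives $\Psi(\mathbf 1)=0$.

Let $h$ be a homogeneous harmonic polynomial of degree $j$, with $1\le j\le L$. The design property and the reproducing formula for spherical harmonics give
$$\sum_ih(u_i)Z_l^{u_i}=\frac{k\,\delta_{jl}}{2j+1}\,h\qquad(1\le l\le L).$$
So the differential of $\Psi$ at $\mathbf 1$ sends the vector $(h(u_i))_i$ to a nonzero multiple of $h$. Hence $\Psi$ is a submersion at $\mathbf 1$ onto the space of harmonic polynomials of degree at most $L$ that vanish at $0$.

The polynomial $\delta^{L+1/2}H(x/\delta)$ tends to zero as $\delta\to0^+$. It therefore equals $\Psi(s)$ for some $s=s(\delta)\to\mathbf 1$. For this $s$,
$$\delta^{-L-1/2}\big(V_s(\delta x)-V_s(0)\big)=H(x)+O(\delta^{1/2})$$
locally uniformly. Thus $\nu(V_s)\ge c_1L^3$ for small $\delta$. Taking $L=\lfloor\sqrt{n/C}\rfloor$ and applying Lemma 3 gives $M^=(n)\ge cn^{3/2}$. ∎
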